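\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title{Stable solutions of bistable convolution equations\\
in dimension three are one-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that stable solutions in $\R^3$ of the balanced bistable equation
$u-k*u=f(u)$ depend on one variable only. The kernel is any even, bounded,
compactly supported probability density that is bounded below near the origin.
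It need not be continuous or radial, and there is no restriction on its anisotropy.
No energy bound is assumed.
\end{abstract}

\section*{Introduction}

This paper deals with entire solutions $u:\R^n\to[-1,1]$ of
\begin{equation}\label{EQ}
\mathcal L u=f(u),\qquad
\mathcal L u(x):=\int_{\R^n}\big(u(x)-u(y)\big)\,k(x-y)\,dy .
\end{equation}
The kernel is measurable, and for some positive constants $m_0,M_0,r_0,R_0$,
\begin{equation}\label{K}
k(z)=k(-z),\qquad \int_{\R^n}k=1,\qquad m_0\chi_{B_{r_0}}\le k\le M_0\chi_{B_{R_0}}.
\end{equation}
The nonlinearity $f\in C^\infty([-1,1])$ has exactly three zeros $-1<s_*<1$, and
\begin{equation}\label{F}
f'(\pm1)<0<f'(s_*),\qquad \int_{-1}^1f=0,\qquad f'<1.
\end{equation}
This is the regime in which \eqref{EQ} has smooth standing fronts, see~\cite{BFRW}.
It includes $f(u)=\lambda(u-u^3)$ for $0<\lambda<1$ and, after a normalization,
the mean field equation $m=\tanh(\beta\,k*m)$ for every $\beta>1$.
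As in~\cite{HV}, a solution is called \emph{stable} if some locally integrable
$\psi>0$ solves $\mathcal L\psi=f'(u)\psi$.
\medskip

The symmetry question for \eqref{EQ} is modelled on the stable form of
a conjecture of De Giorgi~\cite{DG}.

\begin{conj}\label{C}
If $n\le7$, every bounded stable solution of $-\Delta u=u-u^3$ in $\R^n$
is a function of one Euclidean variable.
\end{conj}

The case $n=2$ goes back to~\cite{BCN,GG,AC}. The case $n=3$ was settled only
recently, in~\cite{CFFFS} and~\cite{LLW}, and a proof for $n\le7$ appears
in~\cite{OAI}; see also~\cite{GJL}. For the fractional Laplacian
see~\cite{FS,GJX}. All these operators are invariant under rotations.

For \eqref{EQ}, Hamel and Valdinoci~\cite{HV} proved that monotone and stable
solutions in the plane are one-dimensional, for every $f\in C^1$ (see
also~\cite{HRSV}). They asked what happens in higher dimension.
For a general kernel, the interfaces are governed by an
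anisotropic area $\int\Phi(\nu)$, and the critical dimensions are expected to drop.
Indeed, for the local anisotropic Allen--Cahn equation there are stable solutions in
$\R^4$ and monotone solutions in $\R^5$ that are not one-dimensional.
They were built in~\cite{LWWW} from the examples of~\cite{MY}.
Monotone solutions of that equation in $\R^4$ with limits $\pm1$ are
one-dimensional~\cite{CLL}.
So three should be the last dimension in which stability forces symmetry for all
kernels. We prove that it does so there.

\begin{thm}\label{MAIN}
Assume \eqref{K} and \eqref{F}, and let $u:\R^3\to[-1,1]$ be a stable solution of
\eqref{EQ}. Then either $u\equiv\pm1$, or $u(x)=U(e\cdot x)$ for a unit vector $e$
and an increasing function $U$ with $U(\pm\infty)=\pm1$.
\end{thm}

This answers the question of~\cite{HV} in dimension three, for all the kernels
considered there and for nonlinearities as in \eqref{F}. We do not treat arbitrary
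$f\in C^1$.
\medskip

The classical proofs that stable minimal surfaces are flat~\cite{FCS,P} compare the
constant in the stability inequality with the one in the Gauss--Bonnet formula.
For an anisotropic area this works only when the ellipticity ratio of $\Phi$ is
not too large, see~\cite{DHW}. Our proof uses no classification of stable surfaces
and no sharp constant. We cover $\{u=0\}$ by nearly flat pieces. Each has a radius
$\rho$ and lies at a distance $\tau$ from the next sheet, and we give it the weight
$$ w_p=\rho^{-a}(\tau\rho^{a})^{-p},$$
where $a>0$ is small. For large $p$, counting shows that some finite families of
pieces have a boundary of arbitrarily small relative weight. For $p=0$, stability
forbids this, unless $u$ is one-dimensional. The main step is to lower $p$ to $0$.
It rests on two facts: where $\tau\ll\rho$, the function $\log(\tau\rho^a)$ behaves as
a strict supersolution, and where $\tau$ is comparable to $\rho$, there is room in
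$\R^3$ for few pieces only.

Several ingredients come from earlier work. The quotient $\nabla u/\psi$ is used as
in~\cite{BCN,AC,HV}. Counting the non-planar points by stability is
done in~\cite{CFFFS}, and bounding the interaction of sheets by stability
in~\cite{WW}. The distance between sheets is the basic tool of~\cite{OAI,GJL}.
The comparison of distance functions in Lemma~\ref{LH} is in the spirit of~\cite{P},
and the separation of a multi-valued graph is used as in~\cite{CM}.

The next five sections prepare the proof of Theorem~\ref{MAIN}, and the last one
completes it.

\section*{Preliminary observations}

We rescale so that $R_0=1$, and we assume $u\not\equiv\pm1$. Parameters will be
fixed in the order
$$\delta,\ \ell_0,\ c_1,\ \eps_1,\ \eps_0,\ \eps_2,\ s_0,\ \eps',\ \eps,\ \rho_0,\ K,\ \rho_1,$$
each sufficiently small or large in terms of the previous ones. We write $A\les B$ for
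$A\le CB$, and $A\approx B$ for $A\les B\les A$. Unless otherwise stated, constants do
not depend on $\rho_0,K,\rho_1$. Discs in $\R^2$ are denoted by $B'_t$, and mean
values by $\avg$.

Put $g(s):=s-f(s)$ and $L\varphi:=g'(u)\varphi-k*\varphi$. Then $g'>0$,
$g'(\pm1)>1$, $g(u)=k*u$ and $L\psi=0$. All derivatives of $u$ are bounded. This
follows by induction from the equation for difference quotients, if one writes
$k$ as a smooth function plus a function with $L^1$ norm below $\frac12\min g'$.
In particular $L\nabla u=0$.

Suppose that $\varphi\ge0$ and $b\varphi=k*\varphi$ with $b\approx1$. A convolution
power of $k$ is bounded below on $B_2$, so that
$\varphi(x)\les\int_{B_1(x)}\varphi\les\varphi(y)$ for $|x-y|\le1$.
This Harnack inequality (compare~\cite{Cov}) applies to $\psi$ and to $1\pm u$.
Hence it also holds for
$$v:=1-|u|>0 .$$

For scalar or vector valued $\varphi$ we define
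$$\D[\varphi](x):=\int k(x-y)\,\psi(x)\psi(y)
\Big|\frac{\varphi(x)}{\psi(x)}-\frac{\varphi(y)}{\psi(y)}\Big|^2dy .$$
Expanding the square gives, for $\varphi\in L^2$,
\begin{equation}\label{G1}
\int\D[\varphi]=2\int\varphi\cdot L\varphi .
\end{equation}
For compactly supported $\eta$ we have
\begin{gather}
\int\eta\varphi\, L(\eta\varphi)=\int\eta^2\varphi L\varphi+\frac12\iint
k(x-y)\varphi(x)\varphi(y)\big(\eta(x)-\eta(y)\big)^2,\label{G2}\\
\eta^2(x)\D[\varphi](x)\les\D[\eta\varphi](x)+\int
k(x-y)|\varphi(y)|^2\big(\eta(x)-\eta(y)\big)^2dy .\label{G3}
\end{gather}
By \eqref{K}, the Harnack inequality and a chain of small balls, for $t\ge1$,
\begin{equation}\label{G4}
\inf_\lambda\int_{B_t(x)}|\varphi-\lambda\psi|^2\le C_t\int_{B_t(x)}\D[\varphi].
\end{equation}

Let $\Sigma:=\{u=0\}$, $T:=\{v\ge\delta\}$ and $\nu:=\nabla u/|\nabla u|$. For small
$\delta$, the set $T$ contains the $10$-neighbourhood of $\Sigma$, and $g'(s)\ge1+c$ for
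$|s|\ge1-\delta$. Thus $\varphi\le(1+c)^{-1}k*\varphi$ at the points outside $T$ where
$\varphi\ge0$ and $L\varphi\le0$. Iterating this inequality gives exponential decay away
from $T$. We call this the \emph{maximum principle}.

Outside $T$ we have $k*v=g'(u)v+O(v^2)$ and $k*v^2\ge(k*v)^2$. Therefore
$L(v-Cv^2)\ge0$ there, if $C$ is large and then $\delta$ is small. Comparing
$u_e:=\partial_eu$ with this supersolution, we get for $|e|=1$ and $t\ge1$
\begin{equation}\label{W1}
|u_e(x)|\les v(x)\sup_{T\cap B_t(x)}|u_e|+e^{-ct},
\qquad\mbox{and so}\quad|\nabla u|\les v .
\end{equation}
Outside $T$ we also have $k*v-v\ge cv$. Using $L\nabla u=0$, we deduce
\begin{equation}\label{W2}
v(x)\les\sup_{B_1(x)}|\nabla u|\les\int_{B_2(x)}|\nabla u|\qquad\mbox{for }x\notin T.
\end{equation}

\begin{lem}\label{L1D}
For $\xi\in\R^3\setminus\{0\}$ there is exactly one $U=U_\xi:\R\to[-1,1]$ with
$$N_\xi U(t):=g(U(t))-\int k(z)U(t-\xi\cdot z)\,dz=0,\qquad U(0)=0,\qquad U(\pm\infty)=\pm1,$$
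and $U'>0$. There is a smooth, even, $1$-homogeneous function $\Phi$, with $D^2\Phi(\xi)>0$ on
$\xi^\perp$, such that
\begin{equation}\label{DPHI}
D\Phi(\xi)=-\frac12\iint k(z)\,z\,U_\xi(t-\xi\cdot z)\,U_\xi'(t)\,dt\,dz .
\end{equation}
If $|\xi|\approx1$ and $V:\R\to[-1,1]$ satisfies $V(0)=0$, $|V'|\les1$ and
$|V-\sgn t|\les e^{-c|t|}$, then
\begin{equation}\label{ST1D}
\|V-U_\xi\|_\infty\les\|N_\xi V\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
Let $W'=-f$ and $W(\pm1)=0$. By~\cite{AB}, the energy
$$\frac14\iint k(z)\big(U(t+\xi\cdot z)-U(t)\big)^2dz\,dt+\int W(U)\,dt$$
has a nondecreasing minimizer among the functions with limits $\pm1$. It solves
$N_\xi U=0$, so it is smooth, and $U'>0$ by the Harnack inequality. Let $\Phi(\xi)$ be
the minimum value.

Uniqueness follows by the usual sliding argument. By the maximum principle, a far
translate of $U$ lies above any other solution. By the Harnack inequality and the
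maximum principle, it can be slid back until the two coincide.

The linearization $L_\xi$ of $N_\xi$ at $U$, acting on $C_0(\R)$, is a compact
perturbation of an invertible operator. Elements of its kernel decay exponentially,
so they are multiples of $U'$, by the one-dimensional form of \eqref{G1}. Hence
$\|V\|_\infty\les\|L_\xi V\|_\infty+|V(0)|$ on $C_0(\R)$. With compactness and
uniqueness, this gives \eqref{ST1D}. Applied to difference quotients in $\xi$, it shows
that $U_\xi$ is smooth in $\xi$, with exponentially decaying derivatives.

Differentiating the energy once gives \eqref{DPHI}. Now differentiate twice in a
direction $\zeta$, write the derivative of $U_\xi$ in this direction as $\vartheta U'$, and
integrate by parts in $t$. The result is
$$D^2\Phi(\xi)[\zeta,\zeta]=\frac12\iint k(z)\,U'(t)U'(t+\xi\cdot z)
\big(\zeta\cdot z+\vartheta(t+\xi\cdot z)-\vartheta(t)\big)^2dz\,dt .$$
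Bound $k$ below by $m_0\chi_{B_{r_0}}$. If $0\ne\zeta\perp\xi$, the mixed term then
vanishes by symmetry, and what remains is positive.
\end{proof}

Fix $\ell_0\ge200$, larger than ten times the length of the intervals
$\{|U_e|\le1-\delta/2\}$ for $|e|=1$. A point $x\in T$ is \emph{good} if $u$ is within
$\eps_2$ of some $U_e(e\cdot y+t)$ in $C^2(B_{\ell_0}(x))$. The other points of $T$ are
\emph{bad}. There is $\ell_1$ such that
\begin{equation}\label{BAD}
\int_{B_{\ell_1}(x)}\D[\nabla u]\ge1/\ell_1\qquad\mbox{for every bad }x .
\end{equation}
Otherwise, a limit of translates would satisfy $\nabla u=\lambda\psi$ with
$\lambda\in\R^3$, without being $\pm1$ or a translate of some $U_e(e\cdot y)$.
If $\lambda=0$, then $u\equiv s_*$, and $g'(s_*)<1$ contradicts \eqref{G1}.
If $\lambda\ne0$, then $u$ is one-dimensional and monotone. Its limits are zeros of $f$,
and multiplying the equation by $u'$ shows that $W$ has the same value at both.
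So they are $\pm1$, which is again a contradiction.

For a good point $x\in\Sigma$, let $\alpha(x)$ be the oscillation of $\nu$ in $B_2(x)$.
Since $L(\nabla u-\lambda\psi)=0$, inequality \eqref{G4} gives
\begin{equation}\label{ALPHA}
\big(\operatorname{osc}_{B_t(x)}\nu\big)^2\les\int_{B_{t+1}(x)}\D[\nabla u]
\qquad\mbox{for }t\le\ell_0/2 .
\end{equation}

Let $\sigma(x)$ be the supremum of the $t\ge0$ such that $B_t(x)$ contains no bad point
and, for some unit vector $e$, $\nu$ is within $\eps_1$ of $\pm e$ on $\Sigma\cap B_t(x)$.
Either $\sigma\equiv\infty$, or $\sigma$ is finite and $1$-Lipschitz. We put
$$\omega:=e^{-c_0\sigma},$$
with $c_0>0$ so small that all the errors $\sigma^Ce^{-c\sigma}$ below are $O(\omega)$.
If $\sigma(x)\ge s_0$, then in $B_{\sigma(x)/2}(x)$ the set $\Sigma$ consists of disjoint
graphs of small slope, the \emph{sheets}, and $T$ consists of \emph{layers} of bounded
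width around them. The field $\nu$ is nearly constant on each layer, and nearly opposite
on consecutive layers.

We say that $\Sigma$ is \emph{flat} at $y$ with radius $t$ if it contains a graph through
$y$, of slope at most $\eps_0$, over the disc of radius $t$ in $T_y\Sigma$.
If $\sigma(x)<\infty$ and $t=C(1+\sigma(x))$, then
\begin{equation}\label{NF}
\mbox{$B_{3t}(x)$ contains a bad point, or a point where $\Sigma$ is not flat with radius $t$.}
\end{equation}
Indeed, otherwise two such graphs would meet $B_{1+\sigma(x)}(x)$ with an angle at least
$\eps_1\gg\eps_0$ between their base planes, and they would cross.

\section*{The equation of a single sheet}

Let $\mathcal O\subset\R^2$ be open. In some orthonormal coordinates $x=(x',t)$, let
$h:\mathcal O\to\R$ have $|\nabla h|\le4\eps_1$ and graph in $\Sigma\cap\{\sigma>s_0\}$.
Functions on the graph are regarded as functions of $x'$. We call a function $q\ge0$
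\emph{controlled} if
$$\int q\,\eta^2\,dx'\les\int\big(|\nabla\eta|^2+\omega\eta^2\big)\,dx'$$
for all Lipschitz $\eta$ with compact support in $\mathcal O$, at distance at least $C$
from $\partial\mathcal O$. Averages of a controlled function over discs of fixed radius
are controlled. Let $d(x')\in(0,\infty]$ be the vertical distance from the graph to the
next zero of $u$, on the side where $u>0$. Finally, put $\mathcal A(P):=D_P[\Phi(-P,1)]$.

\begin{prop}\label{PSH}
At distance at least $C$ from $\partial\mathcal O$ we have
$$\dv\mathcal A(\nabla h)=\dv G+b,$$
where $|G|\les1$, and the function $|G|^2+|b|+\alpha^2+e^{-Cd}$ is controlled.
\end{prop}

\begin{proof}
The change $x\mapsto-x$ preserves both \eqref{EQ} and the statement, so we may assume
$u_3>0$ on the graph. Let $s(x'):=\sigma(x',h(x'))$. Let $\Omega$ be the set of points
$(x',t)$ with $|t-h|<s/10$ such that $u(x',\cdot)$ has no zero strictly between $h$ and $t$.
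\smallskip

\emph{Step 1. Isolating the sheet.}
For a unit vector $e$ within an angle $\pi/4$ of $e_3$, put $\varphi_e:=(u_e)_+\chi_\Omega$.
We have $u_e<0$ on the two adjacent layers, so the maximum principle gives
$\varphi_e\les e^{-c|t-h|}$. Where $\varphi_e>0$, we have
$L\varphi_e=k*(u_e-\varphi_e)\le0$, except within a bounded distance of
$\{|t-h|=s/10\}$. Hence $\int\varphi_eL\varphi_e\,dt\le C\omega$.
By \eqref{G1}, \eqref{G2} and \eqref{G3},
\begin{equation}\label{CT}
\int\D[\varphi_e](x',t)\,dt\quad\mbox{is controlled.}
\end{equation}
Near the graph, $\varphi_e=u_e$. Using three directions $e$ and \eqref{ALPHA}, we see
that the squared oscillation of $\nu$ across the layer is controlled, and so is $\alpha^2$.
\smallskip

\emph{Step 2. The ends of the profile.}
Let $\Omega_1:=\Omega\cap\{u_3>c_1v\}$. For small $c_1$ it contains the
$10$-neighbourhood of our layer. On $\Omega_1$ we have $v\les e^{-c|t-h|}$. We claim that
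\begin{equation}\label{CUT}
v^2(y)\les\int_{B_4(y)}\D[\varphi_{e_3}]+e^{-cs}\qquad\mbox{for }y\in\partial\Omega_1 .
\end{equation}
We may assume $v(y)\ge e^{-c's}$ with $c'$ small. Then $y\notin T$,
$u_3(y)=c_1v(y)$ and $B_4(y)\subset\Omega$. By \eqref{W1}, we have
$|u_1|+|u_2|\les\eps_1v(y)$ and $|u_3|\les v(y)$ in $B_4(y)$.

Normalize $\psi(y)=1$ and put $\phi:=u_3/v(y)$. If the integral in \eqref{CUT} is
$o(v^2(y))$, then $\phi_+=\lambda\psi+o(1)$ in $L^2(B_4(y))$, by \eqref{G4}.
The identity $k*\phi(y)=g'(u(y))c_1$ first gives $\lambda\ge c_1-o(1)$. So
$\{\phi\le0\}$ has measure $o(1)$, and $\phi=\lambda\psi+o(1)$. The same identity then
gives $\lambda=c_1+o(1)$. Now \eqref{W2} reads $1\les c_1+\eps_1+o(1)$, which is false.
This proves \eqref{CUT}.

Let $Z$ be the $3$-neighbourhood of $\partial\Omega_1$. By \eqref{CT}, \eqref{CUT} and
the Harnack inequality, both $\int v^2\chi_Z\,dt$ and $\sup_tv^2\chi_Z$ are controlled.
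Each vertical line meets $\partial\Omega_1$ within distance $d$ of the graph, and
$v\ge ce^{-Cd}$ there. Thus $e^{-Cd}$ is controlled.
\smallskip

\emph{Step 3. Comparison with a planar profile.}
Let $\chi$ be a mollification of $\chi_{\Omega_1}$ at scale $1$, and set
$$\bar u:=\chi u+(1-\chi)\sgn(t-h),\qquad \mathcal R:=g(\bar u)-k*\bar u .$$
Then $|\mathcal R|+|\nabla\mathcal R|\les v\chi_Z$ and
$|\bar u-\sgn(t-h)|+|\nabla\bar u|\les e^{-c|t-h|}$.
For $l=1,2$, the tangential derivative $\phi:=\bar u_l+h_l\bar u_3$ satisfies
$$g'(\bar u)\phi-k*\phi=\mathcal R_l+h_l\mathcal R_3
+\int k(x-y)\big(h_l(x')-h_l(y')\big)\bar u_3(y)\,dy .$$
The integral in $t$ of the square of the right side is controlled. So is the integral
of $\phi^2$ across our layer, by Step~1. Off that layer, $g'(\bar u)\ge1+c$. Multiplying
by $\eta^2(x')\phi$ and using \eqref{G2} with $\bar u$ in place of $u$, we find that
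$\int\phi^2dt$ is controlled.

Fix $x'$, and put $P:=\nabla h(x')$ and $\xi:=(-P,1)$. The identity
$g'(\bar u)\nabla\bar u=k*\nabla\bar u+\nabla\mathcal R$ turns local $L^2$ bounds for
$\bar u_l+P_l\bar u_3$ into pointwise bounds. Hence the square of
$$E(x'):=\sup_{|z'|\le1,\ t}|\bar u(x'+z',t+P\cdot z')-\bar u(x',t)|+\sup_t|\mathcal R(x',t)|$$
is controlled. The function $V(t):=\bar u(x',h(x')+t)$ has $|N_\xi V|\les E(x')$.
By \eqref{ST1D}, $|V-U_\xi|\les E(x')$.
\smallskip

\emph{Step 4. The balance of forces.}
Let $J(x',z):=\int\bar u(x'-z',t-z_3)\,\bar u_3(x',t)\,dt$. Integrating by parts and
using Step~3, we get
$$J(x',z)=-J(x'-z',-z),\qquad
J(x',z)=\int U_\xi(t-\xi\cdot z)U_\xi'(t)\,dt+O(E(x')).$$
Also $\int g(\bar u)\bar u_3\,dt=\int_{-1}^1g=0$. So, for a test function $\eta(x')$,
$$\int\eta\,\mathcal R\,\bar u_3\,dx
=-\frac12\iint k(z)\big(\eta(x')-\eta(x'-z')\big)J(x',z)\,dz\,dx' .$$
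Write $\eta(x')-\eta(x'-z')=\int_0^1z'\cdot\nabla\eta(x'-\lambda z')\,d\lambda$ and
shift $x'$. By \eqref{DPHI}, the right side equals
$\int\nabla\eta\cdot(G-\mathcal A(\nabla h))$, where $|G|$ is bounded by a local
average of $C(E+\alpha)$. Finally, $b:=\int\mathcal R\bar u_3\,dt$ satisfies
$|b|\les\int v^2\chi_Z\,dt$.
\end{proof}

This settles the case $\sigma\equiv\infty$. Indeed, $T$ is not empty by the maximum
principle, so $\Sigma$ contains an entire graph, on which $\omega=0$. Logarithmic
cut-off functions show that controlled functions vanish. By \eqref{CT}, each
$\varphi_e$ is a positive multiple of $\psi$. Hence $\nabla u=\lambda\psi$, and $u$ is as
in Theorem~\ref{MAIN}. \emph{From now on we assume that $\sigma$ is finite, and we seek a
contradiction.}
\medskip

Modify $\mathcal A$ for $|P|>1$ so that it is uniformly elliptic. Suppose that
$B'_{1.1t}\subset\mathcal O$, $t\ge2$ and $\int_{B'_{1.1t}}\omega\les1$. The
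\emph{replacement} of $h$ in $B'_t$ is the solution $\tilde h$ of
$\dv\mathcal A(\nabla\tilde h)=0$ with the same boundary values. We have
\begin{equation}\label{REP}
\avg_{B'_t}|h-\tilde h|+t\avg_{B'_t}|\nabla h-\nabla\tilde h|\les1,\qquad
\sup_{B'_{0.9t}}|h-\tilde h|\les\log t .
\end{equation}
This is clear for bounded $t$. For large $t$, the difference $h-\tilde h$ solves a linear
uniformly elliptic equation with data $\dv G+b$, and $\int(|G|^2+|b|)\les1$. So the
first bound is the standard estimate for such data~\cite{LSW}. For the second, test with
the Green function averaged over a unit disc. Its supremum and its Dirichlet integral are
$O(\log t)$, and $h-\tilde h$ is Lipschitz in $B'_{0.9t}$.

By interior estimates, $|\nabla\tilde h|\les\sup|\nabla h|$ in $B'_{0.9t}$. So there the graph
of $\tilde h$ is \emph{$\Phi$-minimal}, that is, stationary for $\int\Phi(\nu)$.

\section*{A covering of the zero set}

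For $y\in\Sigma$, let $r(y)$ be the supremum of the radii with which $\Sigma$ is flat at
$y$, the graph being required to lie in $\{\sigma>\rho_0\}$ and to satisfy
$\int\omega\le1$. If $\sigma(y)\le\rho_0$, put $r(y):=0$. Using the intrinsic distance of
$\Sigma\cap\{\sigma>s_0\}$, define on that surface
$$\rho(x):=1+\tfrac1{100}\inf_y\big(r(y)+\dist_\Sigma(x,y)\big).$$
We discard the components on which $\rho=\infty$. The function $\rho$ is
$\frac1{100}$-Lipschitz. Where $\sigma\ge\rho_0/2$, the surface $\Sigma$ is flat with
radius $50\rho$, and $\int\omega\le1$ on the corresponding graph. For $\rho\ge2$ this is because
$r\ge50\rho$, and for $\rho<2$ it is because the point is good.

Choose a maximal family of points $x_i\in\Sigma\cap\{\sigma\ge\rho_0/2\}$, $i\in I_1$,
whose intrinsic balls of radii $\rho_i/10$ are disjoint, where $\rho_i:=\rho(x_i)$.
Choose also a maximal $1$-separated family $x_i\in T\cap\{\sigma\le\rho_0\}$, $i\in I_0$,
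and put $\rho_i:=1$ for these. Let $I$ be the disjoint union of $I_0$ and $I_1$.
A unit ball contains boundedly many $x_i$. By \eqref{NF},
\begin{equation}\label{NEAR}
\mbox{for every $x\in\R^3$ there is $j\in I$ with $|x_j-x|+\rho_j\les1+\sigma(x)$.}
\end{equation}

For $i\in I_1$, let $h_i$ describe $\Sigma$ over $B'_{50\rho_i}\subset T_{x_i}\Sigma$.
Let $D_i$ be its graph over $B'_{30\rho_i}$, and let the \emph{piece} $P_i$ be its graph
over $B'_{\rho_i}$. The $D_i$ have bounded overlap. Take a partition of unity $\chi_i$,
subordinate to the pieces and smooth at scale $\rho$. Two indices of $I_1$ are
\emph{adjacent} if $\dist_\Sigma(x_i,x_j)\le2(\rho_i+\rho_j)$. We write $N_n(i)$ for the
set of indices within $n$ adjacency steps of $i$. Put
$$\beta_i:=\frac1{\rho_i}+\inf_{P\in\R^2}\avg_{B'_{20\rho_i}}|\nabla h_i-P| .$$
The Poincar\'e inequality, applied to a mollification of $\nabla h_i$, gives
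\begin{equation}\label{BETA}
\beta_i^2\les\rho_i^{-2}+\int_{D_i}\alpha^2 .
\end{equation}
We call $i\in I_1$ \emph{marked} if $\beta_i\ge\eps$ or $\int_{D_i}\omega\ge\eps$.

\begin{lem}\label{LMARK}
There is $C$ such that, for all small $\eps$, every $x_i$ with $i\in I_1$ is within
intrinsic distance $C\rho_i$ of a marked point.
\end{lem}

\begin{proof}
We first show that the oscillation of $\nu$ on an unmarked piece $P_j$ tends to $0$ with
$\eps$. Note that $\rho_j>1/\eps$. Fix $y'\in B'_{\rho_j}$, and let $X(t)$ be the mean
oscillation of $\nabla h_j$ on $B'_t(y')$. By \eqref{REP} and interior estimates,
$X(\lambda t)\le\frac12X(t)+C/t$ for a fixed small $\lambda$. So, for
$2\le t\le\rho_j$, the means of $\nabla h_j$ on $B'_t(y')$ and on $B'_{20\rho_j}$ differ by
$O(\eps+1/t)$. For fixed $t$, a logarithmic cut-off gives
$\int_{B'_{2t}(y')}\alpha^2\les\eps+1/\log(\rho_j/t)$, and this controls the oscillation on
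$B'_t(y')$. It remains to take $t$ large and then $\eps$ small.

Now let $y$ minimize $r(y)+\frac1{10}\dist_\Sigma(x_i,y)$, up to an error $1$. Then
$r(y)+\dist_\Sigma(x_i,y)\les\rho_i$. If $r(y)$ is below a large constant, or if a short
path from $x_i$ to $y$ meets $\{\sigma\le\rho_0\}$, we reach a point with $\rho\les1$, and
its piece is marked. Otherwise $r\ge r(y)/2$ and $\rho\approx r(y)$ on the intrinsic ball
of radius $2r(y)$ about $y$, so boundedly many pieces cover this ball. If none of them
were marked, the ball would contain a graph admissible in the definition of $r(y)$, with
radius $\frac32r(y)$. This is impossible.
\end{proof}

We now smooth $\Sigma$ at scale $\rho$. Let $\Sigma_i$ be the graph over $B'_{35\rho_i}$ of the
replacement of $h_i$ in $B'_{40\rho_i}$. We say that two graphs are \emph{close} if the
derivatives of order $m$ of their difference are $O(\rho^{-m})$ for each $m\ge0$.
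By \eqref{REP} and interior estimates, neighbouring $\Sigma_i$ are close to each other.
Average their signed distance functions, using ambient bump functions of scale $\rho_i$
centred at the $x_i$ and normalized among neighbouring indices. The zero sets of these
averages form an immersed surface $M$, which is close to each $\Sigma_i$. We identify $M$ with
$\Sigma\cap\{\sigma>2\rho_0/3\}$ by projecting along the averaged normals. Test functions
on $M$ will be supported in $\{\sigma\ge3\rho_0/4\}$.

The surface $M$ solves the $\Phi$-minimal surface equation up to an error $O(\rho^{-2})$.
Its second fundamental form $A$ satisfies
\begin{equation}\label{CURV}
\rho|A|+\rho^2|\nabla A|\les\beta:=\sum_i\beta_i\chi_i .
\end{equation}
On $M$ we write $\langle X,Y\rangle:=D^2\Phi(\nu)[X,Y]$ and
$\Delta_\Phi:=\dv_M(D^2\Phi(\nu)\nabla\,\cdot\,)$, where $\nu$ is now the normal of $M$.

Next we measure the distance between sheets. For $i\in I_1$, let $d$ be the vertical
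gap of the graph $h_i$, as in Proposition~\ref{PSH}, and put
$$\tau_i:=\min\Big\{\rho_i,\ \log\rho_i+\inf_{B'_{\rho_i}}d\Big\}\ge1,\qquad
\theta_i:=\rho_i/\tau_i\ge1 .$$
For $i\in I_0$, put $\tau_i=\theta_i=1$.

\begin{lem}\label{LCOUNT}
Let $t$ be large and $\log t\les\tau\le\Theta\les t$. The number of $i\in I_1$ such that
$\rho_i\approx t$, $\tau_i\ge\tau$ and $D_i$ meets a given ball of radius $\Theta$ is at most
$C(\Theta/\tau)\log(2+t/\tau)$.
\end{lem}

\begin{proof}
Split these indices into boundedly many classes, in each of which $x_i/t$, $\rho_i/t$ and
$\nu(x_i)$ are nearly constant. The sheets of one class are ordered graphs over a common
disc of radius $45\rho_i$, and each belongs to boundedly many indices. The lowest and the
highest differ by $O(\Theta)$ at some point. Apply \eqref{REP}, and the Harnack inequality to
the difference of their replacements. It follows that they differ by $O(\Theta)$ at the centre of
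the disc. There, each sheet is followed by a gap of at least
$c\max\{1,\tau-\log\rho_i\}$, and this is at least $c\tau/\log(2+t/\tau)$.
\end{proof}

Set
$$a:=\rho_0^{-6},\qquad
\Theta_i:=\tau_i\theta_i^{a/8}\ \mbox{ if }\theta_i>K,\qquad
\Theta_i:=\rho_i^{a/8}\ \mbox{ if }\theta_i\le K .$$
In both cases $\Theta_i\ge\rho_i^{a/8}$. An index is \emph{small} if $\rho_i\le\rho_1$.
An index that is not small is called
\begin{itemize}
\item \emph{exceptional} if $\sigma\le\Theta_i$ at some point of $D_i$;
\item \emph{thick} if it is not exceptional and $\theta_i\le K$;
\item \emph{thin} if it is not exceptional and $\theta_i>K$.
\end{itemize}

\section*{Two supersolutions}

The first supersolution is a version of $\log\tau$.

\begin{lem}\label{LF}
Let $K$ and $\rho_1$ be large in terms of $a$. If $i$ is thin and $j$ is adjacent to $i$,
then $\tau_j\approx\tau_i$. On the union of the pieces $P_i$ of $M$ for which all of $N_1(i)$ is
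thin, there is a smooth function $F$ with $e^F\approx\tau_i$ on $P_i$,
$|\nabla F|\les1/\rho$, and
$$\Delta_\Phi F+\langle\nabla F,\nabla F\rangle+c|A|^2\le a^3\rho^{-2}.$$
\end{lem}

\begin{proof}
Fix a thin index and drop it from the notation. Over
$\mathcal O:=B'_{30\rho}\cap\{d<\Theta/4\}$, the next sheet is a graph, say of $h+d$. Its slope is
at most $4\eps_1$, and $\sigma\ge\Theta/2$ on it. So $\int\omega\le1$ on both graphs.
Subtracting their equations, we see that $D:=d+\tau$ solves a uniformly elliptic equation
$\dv(\hat A\nabla D)=\dv G+b$ in $\mathcal O$, with $|G|\les1$ and $|G|^2+|b|$ controlled.

We show that $\mathcal O\supset B'_{25\rho}$. Put
$$\Theta':=\sqrt{\tau\Theta},\qquad y(D):=D^{-1/2}e^{-D/\Theta'},\qquad
y_*:=y(\Theta/8),\qquad Y:=(y-y_*)_+^2 .$$
For $\tau\le D<\Theta/8$ we have $y/(2D)\le|y'|\les y/\tau$, and hence
$$Y^2\le|Y'|,\qquad |Y'|\les Y+y_*^2/\tau,\qquad (y')^2\les(|Y'|+y_*^2)/\tau .$$
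Moreover $\rho^2y_*^2/\tau\les\theta^2\exp(-\theta^{a/16}/4)\le1$.
Let $\zeta$ be a cut-off function between $B'_{25\rho}$ and $B'_{29\rho}$. Test the equation with
$\zeta^2Y(D)$, and then use the definition of control with $\eta=\zeta(y(D)-y_*)_+$. This gives
$$\int\zeta^2|Y'||\nabla D|^2\les1+\int\zeta^2Y\,(|G|^2+|b|)
\les1+\frac1\tau\int\zeta^2|Y'||\nabla D|^2 .$$
The last term is absorbed, since $\tau\ge\log\rho_1$. So $\log\min\{D,\Theta'\}$ has bounded
Dirichlet integral in $B'_{25\rho}$. It is also $C/\tau$-Lipschitz, so its oscillation is
$O(\sqrt{\log\theta})$. But $\inf D\le2\tau$ and $\log(\Theta'/\tau)=\frac a{16}\log\theta$.
For large $K$, this forces $D<\Theta'$ in $B'_{25\rho}$.

Let $\tilde h$ and $\tilde h+\tilde d$ be the replacements of $h$ and $h+d$ in $B'_{20\rho}$.
Then $\tilde d>0$ solves a linear elliptic equation, so $\tilde d\approx\tilde d(0)$ in
$B'_{15\rho}$. Since $\int_{B'_{20\rho}} e^{-Cd}\les1$, the first bound in \eqref{REP} gives
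$\tilde d(0)\ge c\log\rho$. The second then gives $d+\log\rho\approx\tilde d(0)$ at all
points of $B'_{15\rho}$. Therefore $\tau_j\approx\tilde d(0)\approx\tau$ for adjacent $j$.

The coefficients of the equation for $\tilde d$ differ from $D\mathcal A(\nabla\tilde h)$ by
$O(1/\theta)$, at scale $\rho$. So $J:=\tilde d/\sqrt{1+|\nabla\tilde h|^2}$, regarded as a
function on $M$, nearly solves the Jacobi equation:
$$\Delta_\Phi J+\operatorname{tr}\big(D^2\Phi(\nu)A^2\big)J=o(1)\,J/\rho^2
\qquad\mbox{as }K,\rho_1\to\infty .$$
Thus $F_i:=\log J$ satisfies the required inequality, with $o(1)$ in place of $a^3$.
Up to a factor $1+O(1/\theta+1/\tau)$, the function $J$ is the distance between the two
replacements. The replacements for adjacent thin indices differ by $O(1)$. Hence
$F_i-F_j=o(1)$, and by interpolation this holds in $C^2$ at scale $\rho$.
We take $F:=\sum\chi_iF_i$.
\end{proof}

The second supersolution is a version of $\log\rho$. Let $\mathsf g$ be the metric
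$(D^2\Phi(\nu))^{-1}$ on $M$, and set
$$R(x):=\min_{i\ \mathrm{marked}}\big(\dist_{\mathsf g}(x,x_i)+\rho_i\big),\qquad H:=\log R .$$
By Lemma~\ref{LMARK} and the Lipschitz property of $\rho$, we have $R\approx\rho$,
uniformly in $\eps$. Also $\langle\nabla H,\nabla H\rangle=R^{-2}$ almost everywhere.
Since $\Phi$ is anisotropic, $\Delta_\Phi H$ contains errors that are linear in the
curvature. We remove them by using that $\Sigma$ is embedded.

\begin{lem}\label{LH}
Given $\eps'>0$, there are $\eps$, $\ell$ and $C$ with the following property.
Let $\mathcal N$ be the union of the pieces within $\ell+2$ steps of a marked one. Then
every Lipschitz $\varphi$ with compact support satisfies
$$-\int_M\langle\nabla(\varphi^2),\nabla H\rangle\le\eps'\int_M|\nabla\varphi|^2
+C\int_M\frac{\varphi^2}{\rho^3}+C\int_{\mathcal N}\frac{\varphi^2}{\rho^2}.$$
\end{lem}

\begin{proof}
\emph{Step 1. Comparison along geodesics.}
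By \eqref{CURV}, the Gauss curvature $\mathsf K$ of $\mathsf g$ is $O(\beta/\rho^2)$, and
$\Delta_\Phi-\Delta_{\mathsf g}$ is a vector field of size $O(\beta/\rho)$. The singular
part of the measure $\Delta_{\mathsf g}H$ is nonpositive. So we can write its positive and
negative parts as $mR^{-2}$ and $\mu$, where $m$ is a function. Then
\begin{equation}\label{DH}
\Delta_\Phi H\le C(m+\beta)\rho^{-2}-c\mu .
\end{equation}
Use polar coordinates about each marked point, along the geodesics that realize $R$.
Their Jacobian satisfies $J''=-\mathsf KJ$, and $m=(RJ'/J-1)_+$. Where $m>0$, this gives
\begin{equation}\label{RIC}
Rm'=-m-m^2-R^2\mathsf K,\qquad (mJ)'=-R\,\mathsf KJ .
\end{equation}
The first identity shows that $m\les1+\rho/t$, where $t$ is the distance from the marked
point. It also shows that $m\les\eps$ at more than $\ell/2$ steps from the marked
pieces, if $\ell$ is large in terms of $\eps$. There we have $\beta\le\eps$ as well.

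Split $\varphi^2$ by a quadratic partition of unity into a part supported in $\mathcal N$
and a part that vanishes within $\ell$ steps of the marked pieces. For the first part,
the lemma follows from $m\les1+\rho/t$ and the compactness of $H^1\subset L^6$ on a disc.
So we may assume that $\varphi$ is of the second kind.

Integrate $\varphi^2mJ\,(-1/R)'$ by parts along the geodesics. The term at the cut point is
nonpositive, so \eqref{RIC} gives
\begin{equation}\label{MM}
\int\frac{\varphi^2m}{\rho^2}\les\int\frac{\varphi^2\beta}{\rho^2}+\int m|\nabla\varphi|^2
\les\int\frac{\varphi^2\beta}{\rho^2}+\eps\int|\nabla\varphi|^2 .
\end{equation}

\emph{Step 2. Decay of the curvature where $\mu$ is small.}
If $i$ and $j$ are exactly $n$ steps apart, put $\pi_{ij}:=(1+n)^{-2}/\#N_n(j)$, so that
$\sum_i\pi_{ij}\le2$. We claim that there is $n_0$, independent of $\eps$, with the
following property. If $\beta$, $m$ and the total mass of $\mu$ are at most $1/n_0$ on the
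pieces of $N_{n_0}(i)$, then
\begin{equation}\label{DEC}
\beta_i\le\frac{n_0}{\rho_i}+\frac18\max_{j\in N_{n_0}(i)}\pi_{ij}\beta_j .
\end{equation}

Suppose not. Take counterexamples with $n_0\to\infty$, and rescale them by $\rho_i$.
The surfaces converge to a plane on any fixed number of steps from $i$. Let $z$ be a
complex coordinate in which the limit of $\mathsf g$ is $|dz|^2$. The limit of the rescaled
$H$ is harmonic, and $|\nabla e^H|=1$. So $e^H$ is locally the modulus of a holomorphic
function whose derivative has modulus $1$. After a translation, $H=\log|z|$.

Since $\rho\approx R$, this description continues along every path in $\{z\ne0\}$. We obtain
multi-valued graphs over sets that exhaust the universal cover of $\{z\ne0\}$. Each piece
has size about $1$ in the variable $\log z$. Hence $\#N_n(i)\les n^2$ for each fixed $n\ge1$, far
enough along the sequence. The failure of \eqref{DEC} then gives $\beta_j\les n^4\beta_i$ on $N_n(i)$.

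Subtract an affine function from the graphs and divide by $\beta_i$. Since
$\beta_i\rho_i\to\infty$, they converge to a harmonic function $h$ on the cover, which is
not affine. It satisfies $|z\,\partial_z^2h|\les(1+|\log z|)^4$. By the Liouville theorem,
$z\,\partial_z^2h$ is a nonzero polynomial in $\log z$. So, up to a constant,
$h=\operatorname{Re}(z\,Q(\log z))$ for a nonconstant polynomial $Q$. The difference between
consecutive turns of $h$ is
$$\operatorname{Re}\Big(z\,\big(Q(\log z+2\pi\mathrm i)-Q(\log z)\big)\Big),$$
and it takes both signs. On the other hand, $\Sigma$ is embedded, so the corresponding
difference for $\Sigma$ does not change sign. By \eqref{REP} it has the same limit in
$L^1_{\rm loc}$. This contradiction proves \eqref{DEC}.
\smallskip

\emph{Step 3. Summation.}
Take $\eps\ll1/n_0$ and $\ell\gg n_0$, and let $\varphi_i$ be the mean of $\varphi$ on $P_i$.
In the next display, $j\in N_{n_0}(i)$, and the integrals are over the pieces of $N_{n_0+1}(i)$.
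The Poincar\'e inequality gives
$$\varphi_i^2\le2\varphi_j^2+C\int|\nabla\varphi|^2,\qquad
\varphi_i^2\,\mu\Big(\bigcup_{j\in N_{n_0}(i)}P_j\Big)\le C\int\varphi^2d\mu+C\int|\nabla\varphi|^2 .$$
For the second bound we also used $\int\eta^2d\mu\les\int(|\nabla\eta|^2+\eta^2/\rho^2)$,
which follows from $\mu\le C\rho^{-2}-\Delta_{\mathsf g}H$ by an integration by parts.

For each $i$ with $\varphi_i\neq0$, either \eqref{DEC} holds, or the mass of $\mu$ above exceeds $1/n_0$.
In the latter case we use $\beta_i\le\eps$. Summing over $i$, we get
$$\sum\beta_i\varphi_i^2\le\frac12\sum\beta_j\varphi_j^2+C\int\frac{\varphi^2}{\rho^3}
+C\eps\Big(\int\varphi^2d\mu+\int|\nabla\varphi|^2\Big).$$
Also $\int\varphi^2\beta/\rho^2\les\sum\beta_i\varphi_i^2+\eps\int|\nabla\varphi|^2$.
Insert these bounds and \eqref{MM} into \eqref{DH}. For small $\eps$, the term in $\mu$ is
absorbed, and the lemma follows.
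\end{proof}

\section*{Sets with small boundary}

We make $I$ into a directed graph, as follows.
\begin{itemize}
\item If $i$ is small, then $i\to j$ whenever $|x_i-x_j|+\rho_j\le C_*\rho_1$, where $C_*$ is a
large constant.
\item If $i$ is thick or thin, then $i\to j$ for all $j$ adjacent to $i$.
\item If $i$ is exceptional, choose $x\in D_i$ with $\sigma(x)\le\Theta_i$, and let $i^*$ be
given by \eqref{NEAR} for this $x$. The only edge from $i$ is $i\to i^*$.
\end{itemize}
For $S\subset I$, let $\partial S$ be the set of $i\in S$ with an edge $i\to j\notin S$.
For $0\le p\le8/a$, put
$$w_p(i):=\rho_i^{-a}(\tau_i\rho_i^a)^{-p}=\rho_i^{-b_p}\theta_i^{\,p},\qquad b_p:=a+p(1+a),$$
and $w_p(S):=\sum_{i\in S}w_p(i)$. We call $p$ \emph{amenable} if the infimum of
$w_p(\partial S)/w_p(S)$, over the finite nonempty sets $S$, is zero.
Constants written $C_a$ may depend on $a$, but not on $p$, $K$ or $\rho_1$.

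The exceptional indices have little weight. Namely, for every $j\in I$,
\begin{equation}\label{EXC}
\sum_{i\ \mathrm{exceptional},\ i^*=j}w_p(i)\,\theta_i^{a/8}\le o(1)\,w_p(j),
\end{equation}
where $o(1)$ tends to zero, uniformly in $j$ and $p$, if $K\to\infty$ and $\rho_1$ is large in
terms of $K$.

To see this, consider first the terms with $\theta_i>K$. Group them according to the dyadic
sizes $\Theta\ge c\rho_j$ and $\theta\ge K/2$ of $\Theta_i$ and $\theta_i$. In one group,
$\rho_i\approx\Theta\theta^{1-a/8}$, and hence $w_p(i)\le C_a\Theta^{-b_p}\theta^{-7a/8}$.
By Lemma~\ref{LCOUNT}, the group has $O(\theta^{a/8}\log\theta)$ members. So these terms add up
to at most $C_aK^{-a/2}\rho_j^{-b_p}$. For the other terms, $\rho_j\les\rho_i^{1/2}$, and
each dyadic size of $\rho_i$ occurs $O(K\log K)$ times. They add up to at most
$C(a,K)\rho_1^{-a/2}\rho_j^{-b_p}$. Since $\rho_j^{-b_p}\le w_p(j)$, we obtain \eqref{EXC}.

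The two supersolutions show that very thin pieces have little weight too.

\begin{prop}\label{PTAIL}
There are $\kappa=\kappa(a)\in(0,a/8]$ and $C=C(a,K,\rho_1)$ such that, for all finite $S\subset I$,
$\lambda\ge0$ and $p\in[0,8/a]$,
$$w_p\big(S\cap\{\theta>e^\lambda\}\big)\le Ce^{-\kappa\lambda}w_p(S)+Cw_p(\partial S).$$
\end{prop}

\begin{proof}
Put $\hat w(i):=w_p(i)\min\{\theta_i,e^\lambda\}^\kappa$. Let $S^\circ$ be the set of $i$
such that $N_{\ell+10}(i)$ consists of thin elements of $S$. Define
$$\Lambda:=F+aH,\qquad \eta:=\sum_{i\in S^\circ}\chi_i,\qquad
\varphi^2:=\eta^2e^{-aH-p\Lambda}\min\{e^{H-F},e^\lambda\}^\kappa,$$
and write $\mathcal M:=\int\varphi^2/\rho^2$. We denote by $\mathcal B$ any quantity bounded by
$C_a\hat w(S\setminus S^\circ)$. All terms that contain $\nabla\eta$ are of this kind.
Differentiating $\varphi$, we find
\begin{gather}
-\int\langle\nabla(\varphi^2),\nabla\Lambda\rangle\ge
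\int\varphi^2\big(p\langle\nabla\Lambda,\nabla\Lambda\rangle+a\langle\nabla H,\nabla\Lambda\rangle\big)
-C\kappa\mathcal M-\mathcal B,\label{T1}\\
\int|\nabla\varphi|^2\le Cp^2\int\varphi^2\langle\nabla\Lambda,\nabla\Lambda\rangle
+Ca^2\mathcal M+\mathcal B.\label{T2}
\end{gather}

A thin index has $\int_{D_i}\omega<\eps$. So the marked indices near the support of $\varphi$
have $\beta_i\ge\eps$. As $\rho_1\to\infty$, the rescaled neighbourhoods of such pieces
subconverge to connected $\Phi$-minimal surfaces that are not planar. The Gauss map of such a
surface is quasiregular and nonconstant, so $A\ne0$ almost everywhere. Thus, on each
piece of $\mathcal N$ that meets the support of $\varphi$, the set $\{\rho|A|<c\}$ has
arbitrarily small relative measure, if $c$ is small and $\rho_1$ is large. By the H\"older and
Sobolev inequalities on these pieces, the last term in Lemma~\ref{LH} is at most
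$\eps'\int|\nabla\varphi|^2+C\int|A|^2\varphi^2$. Here $C$ does not depend on $a$, so we may assume
that $Ca$ is smaller than the constant $c$ of Lemma~\ref{LF}. The two lemmas then give
\begin{equation}\label{T3}
-\int\langle\nabla(\varphi^2),\nabla\Lambda\rangle\le
-\int\varphi^2\langle\nabla F,\nabla F\rangle+2a\eps'\int|\nabla\varphi|^2+2a^3\mathcal M .
\end{equation}

We fix $\eps'$ so that $16C\eps'\le1$, for the constant $C$ in \eqref{T2}. Since $ap\le8$, the
first term of \eqref{T2}, when inserted in \eqref{T3}, is absorbed by the first term of \eqref{T1}.
Moreover,
$$\langle\nabla F,\nabla F\rangle+a\langle\nabla H,\nabla\Lambda\rangle
\ge\tfrac34a^2\langle\nabla H,\nabla H\rangle\ge ca^2\rho^{-2}.$$
With $\kappa:=a^3$ and $a$ small, we conclude that $\mathcal M\le\mathcal B$. Hence
$\hat w(S)\le C_a\hat w(S\setminus S^\circ)$.

From each element of $S\setminus S^\circ$, a path of bounded length through thin elements of $S$
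leads to an element of $S$ that lies in $\partial S$ or is not thin. By Lemma~\ref{LF},
$\hat w$ changes by a factor at most $C_a$ along this path. So
$$\hat w(S)\le C_a\,\hat w(\partial S)+C_a\,\hat w\big(\{i\in S\setminus\partial S:\ i\mbox{ is not thin}\}\big).$$
The exceptional indices in the last set have $i^*\in S$, so they are absorbed by \eqref{EXC}.
The small and thick ones have $\theta_i\le\rho_1$. Therefore
$\hat w(S)\le Ce^{\kappa\lambda}w_p(\partial S)+Cw_p(S)$, which implies the statement.
\end{proof}

\begin{prop}\label{PAM}
The exponent $p=0$ is amenable.
\end{prop}

\begin{proof}
In this proof, constants may depend on $a$, $K$ and $\rho_1$. Along every edge $i\to j$ we have
$|x_i-x_j|+\rho_j\le C_2\rho_i$.

First we show that $p=8/a$ is amenable. In this case $w_p\le\rho^{-8}$. For a large integer $t$,
consider the sets $S_n:=\{\rho_i\le t,\ |x_i|\le nC_2t\}$, $1\le n\le t$. Their weights lie
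between $c$ and $Ct^6$. So $w_p(S_n\setminus S_{n-1})=o(1)w_p(S_n)$ for some $n$, as
$t\to\infty$. The other elements of $\partial S_n$ have $\rho_i\ge t/C_2$, and their total
weight is $O(t^{-2})$.

It remains to find $\gamma_0>0$ such that, if $p$ is amenable, $0\le q<p$ and
$\gamma:=(1+a)(p-q)\le\gamma_0$, then $q$ is amenable. We take
$$N:=\frac{3+8/a}{a},\qquad \gamma_0:=\frac{\kappa}{2(N+1)} .$$

Let $\lambda$ be a large integer, and choose $S$ with
$w_p(\partial S)\le e^{-\kappa\lambda}w_p(S)$. Put $S':=S\cap\{\theta\le e^\lambda\}$.
By Proposition~\ref{PTAIL}, $w_p(S\setminus S')\le Ce^{-\kappa\lambda}w_p(S)$.
Each $i\in\partial S'\setminus\partial S$ has an edge to some $j\in S\setminus S'$.
If $i$ is not exceptional, then $\rho_i\approx\rho_j$ and $\theta_i\le\theta_j$. So
$w_p(i)\le Cw_p(j)$, and each $j$ arises boundedly often. For exceptional $i$ we use
\eqref{EXC}. Hence
\begin{equation}\label{SP}
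w_p(\partial S')\le Ce^{-\kappa\lambda}w_p(S').
\end{equation}

For $t=1,2,4,\dots$, put $t':=te^{N\lambda}$ and
$$X_t:=S'\cap\{\rho<2t\},\qquad Y_t:=\partial S'\cap\{\rho\le t'\}.$$
On $S'$ we have $(\rho e^{-\lambda})^\gamma\le w_q/w_p\le\rho^\gamma$. Summing over these $t$,
$$\sum_tt^{-\gamma}w_q(X_t)\ge e^{-\gamma\lambda}w_p(S'),\qquad
\sum_tt^{-\gamma}w_q(Y_t)\le C_\gamma e^{N\gamma\lambda}w_p(\partial S').$$
By \eqref{SP} and the choice of $\gamma_0$, there is $t$ such that $X:=X_t$ is not empty and
\begin{equation}\label{CORE}
w_q(Y_t)\le C_\gamma e^{-\kappa\lambda/2}w_q(X).
\end{equation}
Note that $w_q(X)\ge(2t)^{-b_q}\#X$. For $0\le n\le\lambda^2$, define
$$S_n:=\big\{i\in S':\ \rho_i\le t',\ \mbox{and } |x_i-x_j|\le nC_2t'\mbox{ for some }j\in X\big\}\supset X .$$

By Lemma~\ref{LCOUNT}, a ball of any radius $s\ge1$ contains $O(\lambda e^\lambda)$ points $x_i$
with $i\in S'$ and $\rho_i\approx s$. This has two consequences. First, the elements of $S_n$
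with $\rho_i\ge t'/C_2$ number at most $e^{2\lambda}\#X$. Since $b_q\ge a$, their weight is at most
\begin{equation}\label{TOP}
Ce^{2\lambda}\,\#X\;t^{-b_q}e^{-Na\lambda}e^{q\lambda}\le Ce^{-\lambda}w_q(X).
\end{equation}
Second, all elements of $S_n\setminus X$ have $2t\le\rho_i\le t'$, and so
$w_q(S_{\lambda^2})\le e^{C\lambda}w_q(X)$. Hence there is $n\ge1$ with
\begin{equation}\label{SIDE}
w_q(S_n\setminus S_{n-1})\le C\lambda^{-1}w_q(S_n).
\end{equation}
An element of $\partial S_n$ lies in $Y_t$, or has $\rho_i\ge t'/C_2$, or is not in $S_{n-1}$.
By \eqref{CORE}, \eqref{TOP} and \eqref{SIDE}, $w_q(\partial S_n)/w_q(S_n)\to0$ as
$\lambda\to\infty$.
\end{proof}

\section*{Proof of Theorem~\ref{MAIN}}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
We show that Proposition~\ref{PAM} contradicts stability. Write $w:=w_0=\rho^{-a}$, and take a
finite set $S$ for which $w(\partial S)/w(S)$ is very small. Here $o(1)$ denotes a quantity that,
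for fixed $\rho_0$, can be made arbitrarily small by choosing $K$, then $\rho_1$, and then $S$.
Let $S'$ be the set of non-exceptional elements of $S$. By \eqref{EXC},
$w(S\setminus S')=o(1)w(S)$. So the indices within a bounded number of steps of
$\partial S\cup(S\setminus S')$ have weight $o(1)w(S)$, and we disregard them below.
\smallskip

\emph{Step 1. The exponential errors.} We claim that
\begin{equation}\label{OM}
\sum_{i\in S'\cap I_1}w(i)\int_{D_i}\omega\les\big(e^{-c\rho_0}+o(1)\big)w(S).
\end{equation}
If $i$ is not small, then $\sigma\ge\rho_i^{a/8}$ on $D_i$, and the integral is $o(1)$.
If $i$ is small, the part of $D_i$ where $\sigma>\rho_1$ also contributes $o(1)$.
To any other point of $D_i$, where $\sigma\approx s\in[\rho_0/4,\rho_1]$ with $s$ dyadic,
we assign the index $j$ given by \eqref{NEAR}. Then $i\to j$, so $j\in S$, and
$w(j)\ge cs^{-a}$. For given $j$ and $s$, the points assigned to $j$ have area $O(s^3)$.
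Summing $s^{3+a}e^{-cs}$ over $s$ gives \eqref{OM}.
\smallskip

\emph{Step 2. The test function.}
On $\Sigma^*:=\Sigma\cap\{\sigma>2\rho_0/3\}$ put
$$\eta:=\sum_{i\in S'\cap I_1}\chi_i,\qquad \varphi:=\rho^{-a/2}\eta,$$
with $\varphi=0$ on the discarded components. Then
\begin{equation}\label{EN}
\int_{\Sigma^*}|\nabla\varphi|^2\les\big(a^2+o(1)\big)w(S).
\end{equation}
Define $\phi$ on $T$ as follows. If $\sigma(x)>3\rho_0/4$, let $\phi(x)$ be the value of
$\varphi$ at the nearest point of $\Sigma$. Otherwise, let $\phi(x)$ be $1$ or $0$, according
to whether or not the nearest $x_i$ with $i\in I_0$ has $i\in S$. Away from $\partial S$, the two
rules agree where $2\rho_0/3<\sigma<0.9\rho_0$, because $\rho=1$ there.

Let $Y$ equal $\phi\nabla u$ on $T$ and be the bounded solution of $LY=0$ outside $T$. It is given
by a Neumann series and decays exponentially. On $T$ we have
$LY(x)=g'(u(x))Y(x)-\int_T\tilde k(x,y)Y(y)\,dy$, where
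$$\tilde k(x,y):=\sum_{n\ge0}\int_{(\R^3\setminus T)^n}
\frac{k(x-y_1)k(y_1-y_2)\cdots k(y_n-y)}{g'(u(y_1))\cdots g'(u(y_n))}\,dy_1\cdots dy_n $$
and the term $n=0$ is $k(x-y)$. This kernel is symmetric and nonnegative. Its $n$-th term is
$O(e^{-cn})$ and vanishes for $|x-y|>n+1$. The same formula holds for $\nabla u$ in place of $Y$,
and $L\nabla u=0$. So \eqref{G1} gives
\begin{equation}\label{TR}
\int\D[Y]=\iint_{T\times T}\tilde k(x,y)\,\nabla u(x)\cdot\nabla u(y)\,
\big(\phi(x)-\phi(y)\big)^2dx\,dy .
\end{equation}

By symmetry, it suffices to estimate the part where $\phi(x)>\phi(y)$. Suppose that
$\sigma(x)>3\rho_0/4$. A chain $x,y_1,\dots,y_n,y$ cannot jump over a layer. So, for
$n+1<\sigma(x)/20$, it ends in the layer of $x$ or in an adjacent one. In the second case
$\nabla u(x)\cdot\nabla u(y)<0$, and we drop the term. The first case contributes
$O(\int_{\Sigma^*}|\nabla\varphi|^2)$ in total. The longer chains contribute
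$O(\omega(x)\phi^2(x))$ for each $x$. Suppose instead that $\sigma(x)\le3\rho_0/4$. Then, away from
$\partial S$, we have $\phi=1$ on $T\cap B_{\rho_0/10}(x)$, and $x$ contributes $O(e^{-c\rho_0})$.
By \eqref{OM} and \eqref{EN},
\begin{equation}\label{UP}
\mathcal E:=\int\D[Y]+\iint_{T\times T}k(x-y)\big(\phi(x)-\phi(y)\big)^2
\les\big(a^2+e^{-c\rho_0}+o(1)\big)w(S).
\end{equation}

\emph{Step 3. The marked indices have little weight.}
Let $S_*$ be the set of $i\in S'$ that are marked or have $\rho_i\le\rho_0$. We claim that
\begin{equation}\label{FEW}
w(S_*)\les\rho_0^5\big(a^2+e^{-c\rho_0}+o(1)\big)w(S).
\end{equation}
By \eqref{ALPHA} and \eqref{G3}, at a good point $y\in\Sigma$ the quantity
$\alpha^2(y)\inf_{B_3(y)}\phi^2$ is bounded by a multiple of the part of $\mathcal E$ with $x\in B_3(y)$.
A marked index with $\rho_i>\rho_0$ has $\int_{D_i}\omega\ge\eps$ or, by \eqref{BETA},
$\int_{D_i}\alpha^2\ge c$. These indices are therefore accounted for by \eqref{OM} and \eqref{UP}.

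Now let $\rho_i\le\rho_0$. A graph of radius $C\rho_0$ in $\{\sigma>\rho_0\}$ has
$\int\omega<1$. So, by the definition of $\rho$ and by \eqref{NF}, one of two things happens
within distance $C\rho_0$ of $x_i$.

The first possibility is that there is a bad point $y$. Then $\phi=1$ on $T\cap B_{\rho_0/2}(y)$, so
$|Y-\nabla u|\les e^{-c\rho_0}$ on $B_{\ell_1+1}(y)$. By \eqref{BAD},
$\int_{B_{\ell_1}(y)}\D[Y]\ge c$.

The second possibility is that there is no bad point, and $\Sigma$ is not flat with radius $C\rho_0$ at
some point. Then $\nu$ changes by $c\eps_0$ along a path of length $C\rho_0$. On this path
$\rho\les\rho_0$ or $\sigma\le\rho_0$, so that $\phi\ge c$ near it. At some point $y$ of the path,
$\alpha(y)\ge c/\rho_0$.

In both cases, a ball of bounded radius contributes at least $c\rho_0^{-2}$ to $\mathcal E$.
Each point lies in the balls of $O(\rho_0^3)$ indices. This proves \eqref{FEW}.
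\smallskip

\emph{Step 4. The marked indices carry a fraction $ca$ of the weight.}
Let $\tilde\eta$ be $\eta$ multiplied by a cut-off function that vanishes for $\sigma\le3\rho_0/4$ and
equals $1$ for $\sigma\ge\rho_0$. For $s>0$, put $\mathcal M_s:=\int_M\tilde\eta^2\rho^{-2-s}$.
Apply Lemma~\ref{LH} to the function $\tilde\eta R^{-s/2}$, for $s=a$ and for $s=a+\frac12$.
The integral over $\mathcal N$ and the terms that contain $\nabla\tilde\eta$ are bounded by
$Cw(S_*)+o(1)w(S)$. We obtain
$$cs\,\mathcal M_s\le C\eps's^2\mathcal M_s+C\mathcal M_{s+1}+Cw(S_*)+o(1)w(S).$$
The first term on the right is absorbed, since $\eps'$ is small. For $s=a+\frac12$ we use
$\mathcal M_{s+1}\les w(S_*)+\rho_0^{-1}\mathcal M_s$, and we get
$\mathcal M_{a+1/2}\les w(S_*)+o(1)w(S)$. This also bounds $\mathcal M_{a+1}$. The inequality for
$s=a$ now gives
$$a\,w(S)\les w(S_*)+o(1)w(S).$$

Together with \eqref{FEW}, this yields $a\les\rho_0^5(a^2+e^{-c\rho_0})$. Since
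$a=\rho_0^{-6}$, this is false for large $\rho_0$. Hence $\sigma\equiv\infty$, and we saw after
Proposition~\ref{PSH} that the theorem holds in that case.
\end{proof}

We add that Theorem~\ref{MAIN} remains true if stability is understood in the variational
sense, that is, $\int\varphi L\varphi\ge0$ for all $\varphi\in L^2$. In that case
$(L+1/n)^{-1}$ preserves positivity, because replacing $\varphi$ by $|\varphi|$ does not increase
the quadratic form. Apply it to $\chi_{B_1(ne_1)}$ and normalize the result at the origin.
By the Harnack inequality, a subsequence converges to a positive solution $\psi$.

In particular, the theorem applies to the limits as $x_4\to\pm\infty$ of a solution of
\eqref{EQ} in $\R^4$ with $\partial_{x_4}u>0$. Each of these limits is therefore $\pm1$ or a planar front.
\medskip

We do not know whether Theorem~\ref{MAIN} holds for every $f\in C^1$, as its planar
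counterpart in~\cite{HV} does. With several wells, neighbouring sheets may have different
surface tensions, and the proof of Lemma~\ref{LF} no longer applies.

\end{document}
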